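\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,hmargin=1.3in,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\pl}{Pl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Pleijel's nodal domain theorem beyond the optimal partition constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pleijel's nodal domain theorem and its improvements treat nodal domains as disjoint sets with a given first Dirichlet eigenvalue. Such arguments cannot go below the constant of the optimal spectral partition, which in the plane is the honeycomb. We prove that, in every dimension, the Pleijel constant lies below this barrier by an amount depending only on the dimension. The result holds for the Dirichlet, Neumann and Robin problems on smooth Euclidean domains, and on closed real-analytic manifolds. We also show that eigenfunctions cannot grow or decay exponentially across a region in which their nodal domains have uniformly positive density.
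\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected open set with Lipschitz boundary, and let $\Delta=-\di\grad$. Given a real function $h\in L^\infty(\partial\Omega)$, we study the Robin problem
\begin{equation}\label{robin}
\begin{cases}\Delta u=\mu u&\text{in }\Omega,\\ \partial_nu+hu=0&\text{on }\partial\Omega,\end{cases}
\end{equation}
together with the Dirichlet problem. In either case let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues, let $\{u_k\}$ be any orthonormal basis of real eigenfunctions, and let $N_k$ be the number of nodal domains of $u_k$. The \emph{Pleijel constant} is
\[\pl=\limsup_{k\to\infty}\frac{N_k}{k}.\]

Courant's theorem gives $\pl\le1$. For the Dirichlet problem, Pleijel \cite{Pl} and B\'erard and Meyer \cite{BM} proved that
\[\pl\le\gamma(d):=\frac{(2\pi)^d}{\omega_d^2\,j_{(d-2)/2}^{\,d}}<1.\]
Here $\omega_d$ is the volume of the unit ball and $j_\nu$ is the first positive zero of $J_\nu$. Bourgain \cite{Bou}, Steinerberger \cite{Ste} and Donnelly \cite{Don} lowered this constant, using the fact that equal balls cannot fill space. Other boundary conditions were treated by Polterovich \cite{Pol} and L\'ena \cite{Len}, and Hassannezhad and Sher \cite{HS} obtained the improved bound for \eqref{robin} with $h$ of either sign. See \cite{DFV,GHLS} for Lipschitz domains.

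These arguments have a natural limit. Write $\lambda_1(U)$ for the first Dirichlet eigenvalue of an open set $U$. Let $p(\ell)$ be the largest number of disjoint nonempty open sets with $\lambda_1\le1$ that fit in a cube of side $\ell$. Since $p(L)\ge\lfloor L/\ell\rfloor^dp(\ell)$, we may define
\[\theta_d=\sup_{\ell>0}\frac{p(\ell)}{\ell^d}=\lim_{\ell\to\infty}\frac{p(\ell)}{\ell^d},\qquad \gamma_*(d)=\frac{(2\pi)^d}{\omega_d}\,\theta_d.\]
We call $\gamma_*(d)$ the \emph{optimal partition constant}. Weyl's law gives $\pl\le\gamma_*(d)$ for the Dirichlet problem (see \cite{BH} for this point of view), and the results of \cite{Pl,BM,Bou,Ste,Don} are upper bounds for $\gamma_*(d)$. No argument that uses only the disjointness and the first eigenvalues of the nodal domains can do better. In the plane this limit has now been reached: Zhang \cite{Zha} proved the honeycomb conjecture for minimax partitions, which says that
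\[\gamma_*(2)=\frac{4\pi}{\lambda_1(\mathrm{Hex})}\approx0.676,\]
where $\mathrm{Hex}$ is the regular hexagon of area one.

Our first main result is that eigenfunctions stay a definite distance below $\gamma_*(d)$, in every dimension.

\begin{theorem}\label{main}
For every $d\ge2$ there is $\epsilon(d)>0$ with the following property. Let $\Omega\subset\R^d$ be a bounded connected open set with smooth boundary. For the Dirichlet problem, and for the Robin problem with any $h\in L^\infty(\partial\Omega)$,
\[\limsup_{k\to\infty}\frac{N_k}{k}\le\gamma_*(d)-\epsilon(d).\]
\end{theorem}

In particular, the honeycomb bound is not the sharp form of Pleijel's theorem. For $d\ge3$ the value of $\gamma_*(d)$ is unknown, and the proof does not need it.

\begin{remark}\label{rem:growth}
The proof works for any Lipschitz domain on which, for every ball $B\subset\Omega$ and all large $k$,
\begin{equation}\label{growth}
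\|u_k\|_{L^2(B)}\ge e^{-C\sqrt{\mu_k}},
\end{equation}
with $C$ independent of $k$. On a smooth domain, solutions of the heat equation satisfy the observability inequality
\[\|w(T)\|_{L^2(\Omega)}\le e^{C/T}\|w\|_{L^2(B\times(0,T))},\qquad 0<T\le1.\]
See \cite{FZ} for the Dirichlet condition and \cite{FGGP} for bounded Robin coefficients. Taking $w=e^{-\mu_kt}u_k$ and $T=\mu_k^{-1/2}$ gives \eqref{growth}. Theorem \ref{main} also holds on closed real-analytic manifolds; see Theorem \ref{manifold}.
\end{remark}

Our second result is the analytic ingredient of the first. In general, the sizes of an eigenfunction on two fixed balls can differ by a factor $e^{c\sqrt{\mu_k}}$, as whispering gallery modes show. An abundance of nodal domains rules this out.

\begin{theorem}\label{flat}
In the setting of Theorem \ref{main}, let $U\subset\Omega$ be open and connected, let $c>0$, and let $k\to\infty$ along a subsequence. Suppose that each ball $B\subset U$ contains at least $c|B|k$ nodal domains of $u_k$ once $k$ is large enough, depending on $B$. Then for any closed balls $B_1,B_2\subset U$,
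\[\max_{B_1}|u_k|\le e^{o(\sqrt{\mu_k})}\max_{B_2}|u_k|.\]
\end{theorem}

The closest precursor of Theorem \ref{main} is the theorem of Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT} that a nodal partition is minimal only when it is Courant-sharp. Berkolaiko, Kuchment and Smilansky \cite{BKS} identified the nodal deficiency of a generic eigenfunction with the Morse index of its partition. These results concern a single eigenfunction, and give no improvement that survives as $k\to\infty$. Obtaining such an improvement is the main difficulty here.

We do not determine the sharp constant. The number $\epsilon(d)$ comes from compactness arguments and is not explicit, and in the plane we do not reach the value $2/\pi$ conjectured in \cite{Pol}. That value is attained by rectangles, which suggests the following.

\begin{question}
Is the Pleijel constant of a smooth domain in $\R^3$ at most $2/(\pi\sqrt3)$, the value given by product eigenfunctions of a box?
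\end{question}

\section{Proof of Theorem \ref{main}}

We first describe the argument. Suppose that the nodal domains have almost the optimal density. Then most cubes of the size of a few wavelengths meet as many nodal domains as an optimal packing could place in them, since otherwise we could exchange one family for the other and exceed the optimum. This is the idea of saturation from packing theory \cite{FKK}. Next, a local form of Theorem \ref{flat} shows that a saturated solution of at most exponential growth has bounded doubling at \emph{every} point, and not just at most points. For such a solution we lower the eigenvalues of all nodal domains at once by a fixed factor. After rescaling, this gives a packing denser than the optimal one.

Cubes have sides parallel to the axes, and are open unless stated otherwise. We write $B_r=B(0,r)$. By the definition of $\theta_d$ and scaling, if a cube $Q$ contains $N$ disjoint nonempty open sets with $\lambda_1\le\Lambda$, then
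\begin{equation}\label{packing}
N\le\theta_d\,\Lambda^{d/2}|Q|.
\end{equation}
A \emph{wave} is a nonzero real solution of $\Delta u=u$ on a connected open set. We measure its growth by
\[G(x,r)=\log\frac{\sup_{B(x,4r)}|u|}{\sup_{B(x,r)}|u|}.\]

\subsection{Preliminary estimates}

The first lemma removes the boundary condition. It is a variant of the separation into bulk and boundary domains in \cite{Len,HS}; see also \cite{DFV}.

\begin{lemma}\label{cores}
Let $\Omega$ be Lipschitz and $\tau=\sqrt{\mu_k}$. As $k\to\infty$, all but $o(\tau^d)$ nodal domains $D$ of $u_k$ contain a connected open set $U_D$, called a core, such that
\[\diam U_D\le C\tau^{-1/2},\qquad\lambda_1(U_D)\le(1+o(1))\tau^2,\]
uniformly in $D$.
\end{lemma}

\begin{proof}
Let $v_D\in H^1(\Omega)$ be $u_k1_D$, normalized in $L^2$. Testing the equation with $v_D$ and using the trace inequality $\int_{\partial\Omega}v^2\le C\|v\|_{L^2}\|v\|_{H^1}$, we get $\int|\nabla v_D|^2\le\tau^2+C\tau$. By the Gagliardo--Nirenberg inequality, $\int|v_D|^{2+4/d}\le C\tau^2$. The nodal domains are disjoint, so for any $N$ of them and any measurable $S\subset\Omega$, H\"older's inequality gives
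\[\sum_D\int_Sv_D^2\le C|S|^{2/(d+2)}(N\tau^2)^{d/(d+2)}.\]
With $S=\Omega$ this shows that $N_k=O(\tau^d)$. Now let $S$ be the boundary layer of width $\tau^{-1/2}$. Since $|S|\to0$, all but $o(\tau^d)$ domains satisfy $\int_Sv_D^2=o(1)$, uniformly.

Choose smooth functions $\chi_i$ whose supports have diameter less than $\tau^{-1/2}$, with $\sum\chi_i^2=1$ and $\sum|\nabla\chi_i|^2\le C\tau$. Then $\sum_i\int|\nabla(\chi_iv_D)|^2\le\tau^2+C\tau$. Hence, for each domain as above, there is $\chi_i$ supported in $\Omega$ such that $\chi_iv_D$ has Rayleigh quotient at most $(1+o(1))\tau^2$. A suitable component of $\{\chi_iv_D\ne0\}$ is a core.
\end{proof}

If $\Delta f=R^2f$ and $|f|\le1$ in an open set $U$, then $f(x)e^{Rt}$ is harmonic. It follows that $f$ extends holomorphically to a neighbourhood of $U$ in $\C^d$ which depends only on $U$, and that there
\begin{equation}\label{extension}
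|f|\le C_de^{R}.
\end{equation}
The next lemma records two consequences. The first is a Remez inequality, and the second adapts an argument of Donnelly and Fefferman \cite[Section 5]{DF}.

\begin{lemma}\label{remez}
Let $K\subset U$ be a closed ball or cube, and let $A,R\ge1$. Let $f$ be a real solution of $\Delta f=R^2f$ in $U$ with $|f|\le1$ and $\max_K|f|\ge e^{-AR}$.
\begin{itemize}
\item[(i)] For $t\ge0$ we have $|\{x\in K:|f(x)|\le e^{-t}\}|\le Ce^{-t/(CAR)}$, where $C=C(K,U)$.
\item[(ii)] Let $K$ be a cube and $\epsilon>0$. There are $A'\ge1$ and $r_1>0$, depending only on $K,U,A,\epsilon$, such that for each $r\in[1/R,r_1]$,
\[\sup_{B(x,8r)}|f|\le e^{A'Rr}|f(x)|\]
for all $x\in K$ outside a set of measure at most $\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be holomorphic in a neighbourhood of fixed width of a real interval $I$ of bounded length, with $|g|\le1$ and $\max_I|g|\ge e^{-M}$, $M\ge1$. By Jensen's and Harnack's inequalities, on a smaller neighbourhood
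\[g(z)=e^{q(z)}\prod_{j=1}^m(z-z_j),\qquad m+|\re q|+|q'|\le CM.\]
Cartan's lemma then gives $|\{x\in I:|g|\le e^{-t}\}|\le Ce^{-t/(CM)}$. Suppose now that $F$ is holomorphic and bounded by one in a fixed neighbourhood of $K$, with $\max_K|F|\ge e^{-M}$. Integrating in polar coordinates about a maximum point, we find
\begin{equation}\label{sublevel}
|\{x\in K:|F(x)|\le e^{-t}\}|\le Ce^{-t/(CM)}.
\end{equation}
Together with \eqref{extension}, this proves (i).

For (ii), return to $g$ and put $z_j^*=\re z_j-i(|\im z_j|+r)$. For $x\in I$ and real $|s|\le r$, with $r$ small, we have $|x+s-z_j|\le|x+s-z_j^*|$. Since $\log|1+w|\le\re w+|w|^2/2$, it follows that
\[\log\Big|\frac{g(x+s)}{g(x)}\Big|\le CMr+r\Big|\re\sum_j\frac1{x-z_j^*}\Big|+\sum_j\Big(\frac{r^2}{2|x-z_j^*|^2}+\log\Big|\frac{x-z_j^*}{x-z_j}\Big|\Big).\]
Each term of the last sum is nonnegative and has integral at most $3\pi r/2$ over $\R$. The real part of the first sum is a constant multiple of the Hilbert transform of a sum of $m$ Poisson kernels. By the weak $(1,1)$ inequality and Chebyshev's inequality,
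\begin{equation}\label{oneD}
\sup_{|s|\le r}|g(x+s)|\le e^{CMr/\epsilon'}|g(x)|
\end{equation}
outside a subset of $I$ of measure $\epsilon'$, for any $\epsilon'\in(0,1)$.

Set $F_0=(f/(C_de^R))^2$ and $F_j(z)=\frac1{2r}\int_{-r}^rF_{j-1}(z+se_j)\,ds$ for $1\le j\le d$. For small $r$ these functions are holomorphic and bounded by one in a fixed neighbourhood of $K$, and nonnegative at real points. Since $F_0$ has bounded gradient near $K$, we have $\max_KF_j\ge e^{-CAR}$. By \eqref{sublevel}, the segments of $K$ parallel to $e_j$ on which $\max F_{j-1}<e^{-C(\epsilon)AR}$ fill a set of measure at most $\epsilon/(2d)$. On the other segments we apply \eqref{oneD}. Thus $F_j\le e^{C(\epsilon)ARr}F_{j-1}$ outside a set of measure $\epsilon/d$. Combining these inequalities, the mean of $f^2$ over $x+[-r,r]^d$ is at most $e^{C(\epsilon)ARr}f(x)^2$ outside a set of measure $\epsilon$. To finish, replace $r$ by $9r$ and use $f(y)^2\le CR^d\int_{B(y,1/R)}f^2$ and $Rr\ge1$.
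\end{proof}

We also need to know that a nodal domain cannot enter a ball through an arbitrarily thin channel. The proof combines the Remez inequality with Landis' growth argument, following Chanillo, Logunov, Malinnikova and Mangoubi \cite{CLMM}.

\begin{lemma}\label{volume}
There is $c_d>0$ such that the following holds for all $A,r\ge1$. Let $u$ be a wave on $B_{4r}$ with $G(0,r)\le Ar$, and let $D$ be a nodal domain that meets $B_r$. Then either
\begin{itemize}
\item[(a)] $|D\cap B(x,1)|\ge c_d$ for some $x\in B_{2r}$, or
\item[(b)] $|D\cap B_{2r}|\ge c_d\,r\,(A\log(2Ar))^{1-d}$.
\end{itemize}
\end{lemma}

\begin{proof}
Normalize $\sup|u|=1$ and put $v=|u|1_D$. The function $v(x)e^t$ is subharmonic. Hence there is $b=b(d)\in(0,1)$ such that, for $\rho\le1$,
\[|D\cap B(x,\rho)|\le b|B_\rho|\quad\Longrightarrow\quad\max_{\overline{B(x,\rho)}}v\ge e\,v(x).\]
We may assume that $|D\cap B(x,1)|\le b|B_1|$ for all $x\in B_{2r}$, as otherwise (a) holds. For $x\in D\cap B_{2r}$, let $\rho(x)\in(0,1]$ be the smallest radius with $|D\cap B(x,\rho)|=b|B_\rho|$.

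Let $s+w\le2r$ and $V=|D\cap B_{s+w}|$. We claim that
\begin{equation}\label{landis}
V\le b|B_{w/2}|\quad\Longrightarrow\quad\sup_{B_s}v\le\exp\big(-c(w^d/V)^{1/(d-1)}\big).
\end{equation}
Start at $x_0\in D\cap B_s$, and choose $x_{i+1}$ within distance $\rho_i=\rho(x_i)$ of $x_i$ with $v(x_{i+1})\ge e\,v(x_i)$. Since $v\le1$, there is a first $m$ with $|x_m|\ge s+w/2$, and $v(x_0)\le e^{-m}$. The bound on $V$ forces $\rho_i\le w/2$ for $i<m$. The intervals $[|x_i|-\rho_i,|x_i|+\rho_i]$ cover $[s,s+w/2]$, so some disjoint subfamily has $\sum\rho_i\ge w/12$. The corresponding balls are disjoint and lie in $B_{s+w}$, so $b\omega_d\sum\rho_i^d\le V$ over this subfamily. H\"older's inequality gives $m\ge c(w^d/V)^{1/(d-1)}$, proving \eqref{landis}.

Let $s_j=(1+2^{-j})r$ and $y_j=(r^d/|D\cap B_{s_j}|)^{1/(d-1)}$. If $y_j\ge C8^j$, then \eqref{landis} and Lemma \ref{remez}(i) give
\[y_{j+1}\ge c\exp\big(c\,4^{-j}y_j/(Ar)\big).\]
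Therefore, if $C_1=C_1(d)$ is large, the inequality $y_j\ge8^jC_1Ar\log(2Ar)$ passes from $j$ to $j+1$. But $y_j$ is bounded, because $|D\cap B_r|>0$. So this inequality fails for $j=0$, which is (b).
\end{proof}

Finally we state the local form of Theorem \ref{flat}. We say that an open set is \emph{$(c,R)$-wide} if its orthogonal projection onto every hyperplane has $(d-1)$-dimensional measure at least $cR^{1-d}$. Projection does not increase $\lambda_1$. By the Faber--Krahn inequality in dimension $d-1$, an open set with $\lambda_1\le2R^2$ is therefore $(c,R)$-wide with $c=c(d)$.

\begin{proposition}\label{flatlocal}
Let $U\subset\R^d$ be open and connected, and let $R_n\to\infty$. Let $f_n$ be real solutions of $\Delta f_n=R_n^2f_n$ in $U$, with $|f_n|\le1$ and $\max_K|f_n|\ge e^{-AR_n}$ for a fixed compact set $K\subset U$ and a fixed $A$. Suppose there is $c>0$ such that, for each ball $B\Subset U$ and all large $n$, the restriction $f_n|_B$ has at least $c|B|R_n^d$ nodal domains that are $(c,R_n)$-wide. Then for any closed balls $B',B''\subset U$,
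\[\max_{B'}|f_n|\le e^{o(R_n)}\max_{B''}|f_n|.\]
\end{proposition}

The proof is postponed to Section \ref{sec:flat}.

\subsection{Saturated waves}

We call a wave on $W$ \emph{saturated} if every cube in $W$ of side $\ell>10$ meets at least $p(\ell-10)$ of its nodal domains. The margin $10$ only serves to absorb boundary effects. The restriction of a saturated wave to a smaller set is saturated.

Given $A,r_0\ge1$, we call a wave \emph{tame} on a set $X$ if, for every $x\in X$, it is defined on $B(x,4r_0)$ and $G(x,r_0)\le Ar_0$. By Lemma \ref{volume}, a nodal domain $D$ containing a point $x\in X$ then satisfies
\begin{equation}\label{density}
|D\cap B(x,3r_0)|\ge c(d,A,r_0)>0.
\end{equation}

We prove two key propositions. The first says that saturation implies tameness.

\begin{proposition}\label{tame}
For every $A\ge1$ there is a power of two $r_0=r_0(d,A)\ge1$ with the following property. If $L>r_0$ is a power of two and $u$ is a saturated wave on $B_{4L}$ with $G(0,L)\le AL$, then $u$ is tame on $B_L$.
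\end{proposition}

\begin{proof}
By iteration, it is enough to prove the following for all large $r$: if $u$ is saturated on $B_{4r}$ and $G(0,r)\le Ar$, then $G(x,r/2)\le Ar/2$ for all $x\in B_r$.

Suppose this fails for waves $w_n$, radii $R_n\to\infty$ and points $R_nx_n$. We may assume that $x_n\to x_\infty\in\overline{B_1}$. Put $f_n(x)=w_n(R_nx)$ on $B_4$, normalized by $\sup|f_n|=1$. We check the hypothesis of Proposition \ref{flatlocal}.

Fix a ball $B=B(y,4\zeta)\Subset B_4$, put $s=\zeta R_n$, and restrict $w_n$ to $B(R_ny,4s)$. By Lemma \ref{remez}(i), $G(R_ny,s)\le A's$ with $A'$ independent of $n$. By saturation, at least $cs^d$ nodal domains meet $B(R_ny,s)$ for large $n$, where $c=c(d)>0$. Those satisfying alternative (b) of Lemma \ref{volume} have volumes tending uniformly to infinity, so there are only $o(s^d)$ of them. The others satisfy (a), so all their projections have measure at least $c_d/2$. This is the required hypothesis, with a constant depending only on $d$.

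Proposition \ref{flatlocal} gives $\sup_{B_3}|f_n|\le e^{o(R_n)}\sup_{B(x_\infty,1/4)}|f_n|$. Hence $G(R_nx_n,R_n/2)=o(R_n)$, a contradiction.
\end{proof}

The second is a uniform version of the instability found in \cite{HHT,BKS}. No regularity of the nodal set is assumed.

\begin{proposition}\label{deform}
Fix $A,r_0\ge1$. There are $\ell>0$ and $\eta\in(0,1)$, depending only on $d,A,r_0$, with the following property. Let $Q^*$ be a cube whose side is a multiple of $\ell$, and let $u$ be tame on $\overline{Q^*}$. Then there is a diffeomorphism $\Psi$ of $Q^*$ such that
\[\lambda_1(\Psi(D))\le1-\eta\]
for every nodal domain $D$ of $u$ contained in $Q^*$.
\end{proposition}

\begin{proof}
Let $Q$ be a cube of side $\ell$, and write $E(f)=\int_Q(|\nabla f|^2-f^2)$. We refer to the nodal domains of $u|_Q$ as \emph{pieces}. In Steps 1--3, $u$ is tame on $\overline Q$.

\emph{Step 1. A direction of descent.} Let $Q'$ be the concentric cube of side $\ell-8r_0$. A piece contained in $Q'$ has $\lambda_1=1$, so the Faber--Krahn inequality applies to it. Any other piece meeting $Q'$ contains a point of $\partial Q'$, and \eqref{density} applies. Hence the number of pieces meeting $Q'$ is at most
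\[\gamma(d)\frac{\omega_d}{(2\pi)^d}\ell^d+C\ell^{d-1}.\]
Since $\gamma(d)<1$, Weyl's law lets us fix $\ell$ so that this is less than the number $n_-$ of Dirichlet eigenvalues of $Q'$ below one.

Let $\Sigma=\{u=|\nabla u|=0\}$. At a zero of order $m\ge2$, some derivative of $u$ of order $m-2$ has a critical point with nonzero traceless Hessian, which has rank at least two. So $\Sigma$ lies in a countable union of submanifolds of codimension two. In particular $\Sigma$ has zero capacity and $Q\setminus\Sigma$ is connected. Thus $E$ is negative definite on an $n_-$-dimensional subspace of $C_c^\infty(Q'\setminus\Sigma)$. By our choice of $\ell$, this subspace contains a function $\psi$ with
\begin{equation}\label{neutral}
E(\psi)<0,\qquad\int_P(\nabla u\cdot\nabla\psi-u\psi)=0\quad\text{for every piece }P.
\end{equation}

\emph{Step 2. Sharing the gain.} By the H\"older and Sobolev inequalities, we can fix $\sigma=\sigma(d,\ell)>0$ such that
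\begin{equation}\label{thin}
\int_Qf^2\le\frac12\int_Q|\nabla f|^2\qquad\text{if }f\in H^1(Q)\text{ and }|\{f\ne0\}|<\sigma.
\end{equation}
Choose a compact set $K_0\subset Q\cap\{u\ne0\}$ with $|Q\setminus K_0|<\sigma$. Call two pieces adjacent if their boundaries share a point of $Q\setminus\Sigma$. Every point of $Q\setminus\Sigma$ has a neighbourhood meeting either one piece or two adjacent pieces, so the adjacency graph is connected. Choose a finite connected subgraph $\mathcal F$ containing all pieces whose closures meet $K_0\cup\supp\psi$. For each of its edges, choose a small closed ball in $Q\setminus\Sigma$, centred on the common boundary, that meets the closure of no third piece. Let $Y$ be a smooth vector field supported in these balls, and let $K$ be the union of the balls with $K_0\cup\supp\psi$.

Write $\psi=bu+X\cdot\nabla u$, where $(b,X)=\psi\,(u,\nabla u)/(u^2+|\nabla u|^2)$. For small $t$ define
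\[\Phi_t=\mathrm{id}+tX+t^2Y,\qquad T_tf=(1+tb)\,(f\circ\Phi_t).\]
Here $\Phi_t$ is a diffeomorphism of $Q$, equal to the identity outside $K$. By a change of variables,
\begin{equation}\label{change}
E(T_t(u1_P))-E(u1_P)=\int_Pe_t(x,u,\nabla u)\,dx,
\end{equation}
where $e_t$ is a quadratic form in $(u,\nabla u)$ whose coefficients are smooth in $(t,x)$ and vanish for $x\notin K$.

For a vector field $Z$ supported in $K$, put $L_P(Z)=\int_{\partial P}|\nabla u|^2Z\cdot n$. By Green's formula, the integral in \eqref{neutral} equals $L_P(X)$. The function $T_tu$ has derivative $\psi$ at $t=0$, and $\Phi_t^{-1}(P)$ moves with velocity $-X$. Hence the derivative of \eqref{change} at $t=0$ is $2L_P(X)-L_P(X)=0$. The same first variation formula shows that \eqref{change} equals
\[t^2\big(q_P+L_P(Y)\big)+O(t^3),\]
with $q_P$ independent of $Y$. It vanishes for $P\notin\mathcal F$. Since $u$ is a wave and $T_tu-u$ has compact support,
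\[E(T_tu)-E(u)=E(T_tu-u)=t^2E(\psi)+O(t^3).\]
Taking $Y=0$, we find $\sum_{P\in\mathcal F}q_P=E(\psi)<0$.

A field supported in one of the chosen balls contributes opposite amounts to $L_P(Y)$ for the two adjacent pieces, and this amount can be prescribed. As $\mathcal F$ is connected, $(L_P(Y))_{P\in\mathcal F}$ can be any vector with sum zero. We choose $Y$ so that all the numbers $q_P+L_P(Y)$, $P\in\mathcal F$, are equal, and hence negative. We then fix $t>0$ so small that $T=T_t$ satisfies $\|Tf\|_{L^2}^2\le2\|f\|_{L^2}^2$ for all $f$, and that \eqref{change} is at most $-c_u<0$ for every $P\in\mathcal F$.

\emph{Step 3. Uniformity.} Let waves $w_n$ converge to $u$ in $C^1(\overline Q)$. We claim that, for large $n$, the same operator $T$ lowers $E(w_n1_{P_n})$ by at least $c_u/2$ for every piece $P_n$ of $w_n$ that meets $K$.

Take any sequence of such pieces. A connected compact subset of a piece of $u$ eventually contains no zero of $w_n$. Hence, along a subsequence, $1_{P_n}$ converges on $Q\cap\{u\ne0\}$ to the indicator function of the union of a family $\mathcal J$ of pieces of $u$. We may also assume that $w_n>0$ on $P_n$, say, and that there are points $x_n\in P_n\cap K$ with $x_n\to x\in K$. If $u(x)\ne0$, the piece containing $x$ belongs to $\mathcal J\cap\mathcal F$. Otherwise $\nabla u(x)\ne0$, and $w_n$ increases along a segment of fixed length from $x_n$ in the direction $\nabla u(x)$. This segment lies in $P_n$, so the positive piece of $u$ next to $x$ belongs to $\mathcal J\cap\mathcal F$. In both cases, dominated convergence gives
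\[\int_{P_n}e_t(x,w_n,\nabla w_n)\,dx\longrightarrow\sum_{P\in\mathcal J\cap\mathcal F}\int_Pe_t(x,u,\nabla u)\,dx\le-c_u.\]
This proves the claim. A piece of $w_n$ that misses $K$ has volume less than $\sigma$, and its energy is unchanged.

Now normalize waves that are tame on $\overline Q$ to have supremum one on the $4r_0$-neighbourhood of $Q$. By interior estimates, any sequence of them has a subsequence converging in $C^1$ on compact subsets of this neighbourhood. Tameness implies that the limit is nonzero and tame on $\overline Q$. Arguing by contradiction, we therefore obtain $c_1=c_1(d,A,r_0)\in(0,1)$ such that every $u$ tame on $\overline Q$ admits an operator $T$ of the above form with
\begin{equation}\label{gain}
E(T(u1_P))-E(u1_P)\le
\begin{cases}
-c_1\int_Pu^2&\text{if }|P|\ge\sigma,\\
0&\text{if }|P|<\sigma,
\end{cases}
\end{equation}
for all pieces $P$.

\emph{Step 4. Conclusion.} Divide $Q^*$ into cubes of side $\ell$ and apply Step 3 in each. The operators are the identity near the faces, so they combine into a single operator $Tf=m\,(f\circ\Phi)$, with $m$ smooth and $\Phi$ a diffeomorphism of $Q^*$. Let $D\subset Q^*$ be a nodal domain. Up to a null set, $D$ is a union of pieces, and $\int_D|\nabla u|^2=\int_Du^2$. By \eqref{thin}, the pieces of volume less than $\sigma$ carry at most half of $\int_Du^2$. Summing \eqref{gain}, we find that $w=T(u1_D)$ satisfies
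\[\int(|\nabla w|^2-w^2)\le-\frac{c_1}2\int_Du^2\le-\frac{c_1}4\int w^2.\]
Since $w\in H_0^1(\Phi^{-1}(D))$, we may take $\Psi=\Phi^{-1}$ and $\eta=c_1/4$.
\end{proof}

Together, these propositions exclude saturated waves of exponential growth.

\begin{proposition}\label{nosat}
For every $A\ge1$ there is $L=L(d,A)\ge1$ such that no saturated wave on $B_{4L}$ satisfies $G(0,L)\le AL$.
\end{proposition}

\begin{proof}
Take $r_0$ from Proposition \ref{tame}, and then $\ell$ and $\eta$ from Proposition \ref{deform}. Let $L$ be a large power of two and suppose that such a wave exists. It is tame on $B_L$. Choose a cube $Q^*\Subset B_L$ whose side $s\ge L/\sqrt d$ is a multiple of $\ell$. It meets at least $p(s-10)$ nodal domains. By \eqref{density}, at most $Cs^{d-1}$ of them meet $\partial Q^*$, and the rest lie in $Q^*$. The images of the latter under $\Psi$ are disjoint, so \eqref{packing} gives
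\[p(s-10)-Cs^{d-1}\le\theta_d(1-\eta)^{d/2}s^d.\]
This is false for large $L$, since $p(s-10)/s^d\to\theta_d>0$.
\end{proof}

\subsection{From eigenfunctions to saturated waves}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a closed cube $K_1\subset B_1$. Let $A_d$ be the constant $A'$ of Lemma \ref{remez}(ii) for $K=K_1$, $U=B_3$, $A=1$ and $\epsilon=|K_1|/2$. Let $L=L(d,A_d)$ be as in Proposition \ref{nosat}. These numbers depend only on $d$. We choose $\delta\in(0,\theta_d/2)$ below in terms of $d$ and $L$.

Write $\tau_k=\sqrt{\mu_k}$. By Weyl's law, $k\sim\omega_d|\Omega|\tau_k^d/(2\pi)^d$. It is therefore enough to reach a contradiction from the assumption that, along a subsequence,
\begin{equation}\label{contra}
N_k\ge(\theta_d-\delta)|\Omega|\tau_k^d.
\end{equation}

\emph{Step 1. Making the density uniform.} Pick a point $x_D$ in each core given by Lemma \ref{cores}. Along a further subsequence, the measures $\tau_k^{-d}\sum_D\delta_{x_D}$ converge weakly. By \eqref{packing}, the limit is $\rho(x)\,dx$ with $\rho\le\theta_d$. By \eqref{contra}, there is a closed cube $K\subset\Omega$ such that $S=\{x\in K:\rho(x)\ge\theta_d-\delta\}$ has positive measure.

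By \eqref{growth} and interior estimates, Lemma \ref{remez}(ii) applies to suitable multiples of $u_k$ near $K$. Thus there is $A'$ such that, for every small $r$ and all large $k$,
\begin{equation}\label{firstzoom}
\sup_{B(x,8r)}|u_k|\le e^{A'\tau_kr}|u_k(x)|
\end{equation}
on a subset of $S$ of measure at least $2|S|/3$. The constant $A'$ may depend on $\Omega$ and on the subsequence, but not on $r$ or $k$. By Lebesgue's differentiation theorem, the mean of $|\rho-\rho(x)|$ over $B(x,4r)$ tends to zero as $r\to0$, uniformly for $x$ in a subset of $S$ of measure $2|S|/3$.

Take $r_n\to0$, then $k_n$ large enough, and then a point $x_n$ in both subsets. Put
\[R_n=\tau_{k_n}r_n,\qquad f_n(x)=\frac{u_{k_n}(x_n+r_nx)}{\sup_{B(x_n,4r_n)}|u_{k_n}|},\quad x\in B_4.\]
If $k_n$ grows fast enough, then after passing to a subsequence the following hold.
\begin{itemize}
\item $R_n\to\infty$, $\Delta f_n=R_n^2f_n$, $|f_n|\le1$ and $|f_n(0)|\ge e^{-A'R_n}$.
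\item The rescaled cores have diameter $o(1)$ and $\lambda_1\le(1+o(1))R_n^2$.
\item There is a constant $\rho_0\ge\theta_d-\delta$ such that each ball or cube $B\Subset B_4$ contains $(\rho_0+o(1))|B|R_n^d$ cores.
\end{itemize}
For the last property we use that, for fixed $r$ and $\chi\in C_c(B_4)$, weak convergence is uniform over the test functions $\chi((\cdot-x)/r)$, $x\in K$.

\emph{Step 2. Making the growth universal.} The cores are wide and lie in different nodal domains, so Proposition \ref{flatlocal} applies. It gives $\sup_{B_3}|f_n|\le e^{R_n}\max_{K_1}|f_n|$ for large $n$. The constant $A'$ has now disappeared. Pass to the waves $w_n(x)=f_n(x/R_n)$, and let $Q_n$ be the interior of $R_nK_1$. By the choice of $A_d$, with $r=L/R_n$ in Lemma \ref{remez}(ii),
\begin{equation}\label{secondzoom}
\sup_{B(x,8L)}|w_n|\le e^{A_dL}|w_n(x)|
\end{equation}
for $x$ in a subset of $Q_n$ of measure at least $|Q_n|/2$.

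\emph{Step 3. Saturation.} Call a cube in $Q_n$ with integer vertices and side $\ell$ \emph{deficient} if it meets fewer than $p(\ell)$ nodal domains of $w_n$. Suppose there are $m_\ell$ such cubes. Sorting them by their positions modulo $\ell$, we find at least $m_\ell/\ell^d$ disjoint ones. From the family of cores contained in $Q_n$, remove those that meet these cubes. Then insert in each of these cubes $p(\ell)$ disjoint open sets with $\lambda_1\le1$. We gain at least one set per cube, and the sets remain disjoint. By \eqref{packing},
\[(\theta_d-\delta-o(1))|Q_n|+m_\ell/\ell^d\le(\theta_d+o(1))|Q_n|.\]
Hence $m_\ell\le(\delta+o(1))\ell^d|Q_n|$. Summing over $\ell\le8L$, the set of $x$ for which $B(x,4L)$ contains a deficient cube has measure at most $C(d)L^{2d+1}(\delta+o(1))|Q_n|$. We fix $\delta$ so that $C(d)L^{2d+1}\delta<1/4$.

For large $n$ there is then a point $x$ satisfying \eqref{secondzoom} such that $B(x,8L)\subset Q_n$ and $B(x,4L)$ contains no deficient cube. Every cube of side $\ell>10$ contains a cube with integer vertices and side at least $\ell-2$. So $w_n$ is saturated on $B(x,4L)$, and $G(x,L)\le A_dL$. This contradicts Proposition \ref{nosat}, and proves the theorem with $\epsilon(d)=(2\pi)^d\delta/\omega_d$.
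\end{proof}

\begin{theorem}\label{manifold}
After decreasing $\epsilon(d)$ if necessary, the conclusion of Theorem \ref{main} holds on every closed connected $d$-dimensional manifold with a real-analytic Riemannian metric.
\end{theorem}

\begin{proof}
The bound \eqref{growth} is due to Donnelly and Fefferman \cite{DF}, and the proof of Lemma \ref{cores} is unchanged. The function $f(x)e^{Rt}$ is harmonic for a product metric. By analytic elliptic regularity, \eqref{extension} and hence Lemma \ref{remez} hold in analytic charts. Their constants are uniform for metrics that are close to the Euclidean one in a fixed complex neighbourhood. The same is true of Lemma \ref{volume}, whose only other input is the mean value inequality for subsolutions.

We carry out Step 1 in a chart, with $\rho$ the density relative to the Riemannian volume. After passing to a subsequence and making a linear change of coordinates, the rescaled metrics converge to the Euclidean metric uniformly on compact subsets of $\C^d$. The three properties listed in Step 1 thus hold with Euclidean volumes and eigenvalues, except that $f_n$ solves the equation of the rescaled metric. The proof of Proposition \ref{flatlocal} below allows this. Steps 2 and 3 then apply, with a possibly larger $A_d$.

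After a translation we obtain solutions $w_n$ on $B_{8L}$, for metrics tending to the Euclidean one, with $w_n(0)=1$ and $|w_n|\le e^{A_dL}$. A subsequence converges locally in $C^1$ to a wave $w$ with $G(0,L)\le A_dL$. It remains to see that $w$ is saturated on $B_{4L}$.

Let $Q\subset B_{4L}$ be a cube of side $\ell>10$. By Step 3, the concentric cube of side $\ell-8$ meets at least $p(\ell-10)$ nodal domains of $w_n$. As $w$ is analytic and nonzero, the numbers $G(x,1)$ for $w_n$ are bounded uniformly in $x\in B_{4L}$ and large $n$. By Lemma \ref{volume} with $r=1$, each of these domains has volume at least $c>0$ in the concentric cube of side $\ell-2$. It therefore contains a point of that cube at which $|w|\ge c'>0$. Pass to limits of these points. The limits lie in different nodal domains of $w|_{B_{4L}}$, since a path on which $w\ne0$ contains no zero of $w_n$ for large $n$. So $w$ is saturated, contradicting Proposition \ref{nosat}.
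\end{proof}

\section{Nodal domains and exponential growth}\label{sec:flat}

In this section we prove Proposition \ref{flatlocal} and Theorem \ref{flat}. We study limits of $R_n^{-1}\log|f_n|$ in the complex domain, as in the work of Zelditch \cite{Zel} on complex zeros. The model to keep in mind is the wave $e^{\kappa x_1}\cos(\sqrt{1+\kappa^2}\,x_2)$, which does not oscillate in the direction in which it grows. We show that this is a general phenomenon, whereas wide nodal domains force oscillation in every direction.

\begin{proof}[Proof of Theorem \ref{flat}]
Replace $U$ by a connected open set $U'\Subset U$ containing the two balls. By \eqref{growth} and interior estimates, the functions $u_k/\sup_{U'}|u_k|$ satisfy the growth hypothesis of Proposition \ref{flatlocal} with $R=\sqrt{\mu_k}$. A nodal domain contained in a ball $B\Subset U'$ has $\lambda_1=R^2$, and so it is wide. Since $k$ is comparable to $R^d$, the proposition applies.
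\end{proof}

We write $z=x+iy\in\C^d$ and $\zeta\cdot z=\sum\zeta_jz_j$. We use the following standard facts on plurisubharmonic functions; see \cite[Chapters 3 and 4]{Hor}.
\begin{itemize}
\item[(P1)] A sequence that is locally uniformly bounded above on a connected open set either tends to $-\infty$ locally uniformly, or has a subsequence converging to a plurisubharmonic function in $L^q_{\rm loc}$ for all $q<\infty$.
\item[(P2)] If $\varphi_n\to\varphi$ in $L^1_{\rm loc}$, then $\limsup_n\max_K(\varphi_n-g)\le\max_K(\varphi-g)$ for compact $K$ and continuous $g$ (Hartogs' lemma).
\item[(P3)] If $\varphi\le M$ in a complex ball centred at a real point, and $\varphi\le0$ at the real points of the ball, then $\varphi\le C|y|$ in a smaller ball. Here $C$ depends only on $M$ and the radius. This follows by estimating harmonic measure in half-discs of the complex lines $x+\C y$.
\end{itemize}

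We call a plurisubharmonic function $\varphi\not\equiv-\infty$ on a connected open set $V\subset\C^d$ a \emph{wave limit} if it is the $L^1_{\rm loc}$ limit of functions $R_n^{-1}\log|f_n|$, where $R_n\to\infty$, the $f_n$ are holomorphic on open sets exhausting $V$, and
\begin{equation}\label{complexeq}
\sum_{i,j}a_n^{ij}\partial_i\partial_jf_n+R_n\sum_jb_n^j\partial_jf_n+R_n^2f_n=0
\end{equation}
with $a_n^{ij}\to\delta^{ij}$ and $b_n^j\to0$ locally uniformly. Variable coefficients are needed only for Theorem \ref{manifold}. Wave limits are preserved by translations, by adding constants, and by the dilations $\varphi\mapsto\varphi(r\,\cdot)/r$. By a diagonal argument, they are also preserved by $L^1_{\rm loc}$ limits. They satisfy an eikonal equation in the following sense.

\begin{lemma}\label{eikonal}
Let $\varphi$ be a wave limit with $\varphi(z_0)>-\infty$. Suppose that, for some $\zeta\in\C^d$,
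\[\varphi(z_0+z)\le\varphi(z_0)+\re(\zeta\cdot z)+o(|z|)\qquad\text{as }z\to0.\]
Then $\zeta\cdot\zeta=-1$.
\end{lemma}

\begin{proof}
We may assume that $z_0=0$ and $\varphi(0)=0$. Put $g_n=f_ne^{-R_n\zeta\cdot z}$ and fix $\epsilon>0$. By (P2), if $r$ is small and $n$ is large, then $|g_n|\le e^{2\epsilon rR_n}$ for $|z|\le r$. The function
\[|g_n(z)|\,e^{-10\epsilon R_n|z|}\]
is thus at most $e^{-3\epsilon rR_n}$ for $r/2\le|z|\le r$. On the other hand, the mean of $\varphi$ over any small ball about $0$ is nonnegative. By $L^1$ convergence, the displayed function exceeds $e^{-2\epsilon rR_n}$ somewhere near $0$ for large $n$. So its maximum over $|z|\le r$ is attained at a point $z_n$ with $|z_n|<r/2$, and
\[|g_n(z_n+w)|\le|g_n(z_n)|\,e^{10\epsilon R_n|w|},\qquad|w|\le r/2.\]
Cauchy's estimates on a ball of radius $1/(\epsilon R_n)$ give $|\partial^\alpha g_n(z_n)|\le C(\epsilon R_n)^{|\alpha|}|g_n(z_n)|$ for $|\alpha|\le2$. We substitute this in \eqref{complexeq} and let $n\to\infty$, obtaining $|\zeta\cdot\zeta+1|\le C(\epsilon|\zeta|+\epsilon^2)$. Now let $\epsilon\to0$.
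\end{proof}

\begin{proof}[Proof of Proposition \ref{flatlocal}]
By \eqref{extension}, the functions $\varphi_n=R_n^{-1}\log|f_n|$ are plurisubharmonic and uniformly bounded above in a connected complex neighbourhood of $U$. They do not tend to $-\infty$ uniformly on $K$. It suffices to prove the conclusion along a subsequence of any given subsequence, so by (P1) we may assume that $\varphi_n$ converges to a wave limit $\varphi$. We will show that $\varphi$ is constant on $U$.

\emph{Step 1. Oscillation in every direction.} For a plurisubharmonic function $\phi$, consider the distribution
\[\nu_\phi=\big((e\cdot\nabla_x)^2+\partial_t^2\big)\,\phi(x+ite)\]
in the variables $(x,e,t)\in\R^d\times S^{d-1}\times\R$. The map $(e,t)\mapsto y=te$ sends $de\,dt$ to $2|y|^{1-d}dy$, and $|y|^{1-d}$ is locally in $L^{q}$ for some $q>1$. By (P1), $\nu_\phi$ is well defined and depends continuously on $\phi$.

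On almost every complex line $x+\C e$, the Laplacian of $\varphi_n$ is $2\pi/R_n$ times the counting measure of the zeros of $f_n$. Hence $\nu_{\varphi_n}$ is a positive measure, and its part on $\{t=0\}$ counts real zeros. A chord of a ball $B$ on which $f_n$ has $m$ zeros meets at most $m+1$ nodal domains of $f_n|_B$. We integrate this over all chords parallel to $e$. By hypothesis, the integral of $m$ is at least $c^2|B|R_n-O(1)$, uniformly in $e$. Thus for every closed $S\subset S^{d-1}$,
\[\nu_\varphi(\overline B\times S\times\{0\})\ge\limsup_n\nu_{\varphi_n}(\overline B\times S\times\{0\})\ge2\pi c^2|B||S|.\]
Since $B$ and $S$ are arbitrary, we obtain, with $c_0=2\pi c^2$,
\begin{equation}\label{oscillation}
\nu_\varphi\ge c_0\,dx\,de\,\delta_0(dt).
\end{equation}
This inequality is preserved by real translations, by adding constants, by the dilations $\varphi\mapsto\varphi(r\,\cdot)/r$, and by limits.

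\emph{Step 2. A direction of growth.} Suppose that $\varphi|_U$ is not constant. Then there are a ball $B(a,2s)\Subset U$ and a point $a'\in B(a,s)$ with $\varphi(a)<\varphi(a')$. Put $q(x)=\epsilon/(4s^2-|x-a|^2)$. For small $\epsilon>0$, the upper semicontinuous function $\varphi-q$ attains a finite maximum over $B(a,2s)$ at a point $x_0\ne a$. In particular $\kappa=\nabla q(x_0)\ne0$. Since $q$ is real-analytic, (P3) gives
\[\varphi(z)\le\varphi(x_0)+\re q(z)-q(x_0)+C|y|\]
near $x_0$. The functions $(\varphi(x_0+rz)-\varphi(x_0))/r$ vanish at the origin. By (P1), they converge along a sequence $r\to0$ to a wave limit $\psi$ on $\C^d$. It satisfies \eqref{oscillation} and
\[\psi(x+iy)\le\kappa\cdot x+C|y|.\]

\emph{Step 3. No oscillation in that direction.} Let $H(y)$ be the upper semicontinuous regularization of
\[\sup_{x\in\R^d}\big(\psi(x+iy)-\kappa\cdot x\big).\]
It agrees with this supremum almost everywhere. As a function of $z$ it is plurisubharmonic and independent of $x$, so $H$ is convex. Since $H\le C|y|$, it is $C$-Lipschitz.

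Let $y_0$ be a point at which $H$ is differentiable and equal to the supremum. Choose $x_m$ with $\psi(x_m+iy_0)-\kappa\cdot x_m\to H(y_0)$. A subsequence of $\psi(x_m+z)-\kappa\cdot x_m$ converges to a wave limit. This limit is at most $\kappa\cdot x+H(y)$, with equality at $iy_0$ by (P2). Lemma \ref{eikonal} applies with $\zeta=\kappa-i\nabla H(y_0)$, and the imaginary part of $\zeta\cdot\zeta=-1$ gives $\kappa\cdot\nabla H(y_0)=0$. This holds for almost every $y_0$, so $H$ is constant in the direction $e_0=\kappa/|\kappa|$. As $H(0)\le0$, we conclude that
\begin{equation}\label{slow}
\psi(x+ite)-\kappa\cdot x\le C|t|\,|e-e_0|\qquad\text{for all }x,\ t,\ e.
\end{equation}

Choose smooth compactly supported probability densities $\chi$ on $\R^d$ and $\alpha$ on $S^{d-1}$, with $C|e-e_0|\le c_0/4$ on the support of $\alpha$. Define a locally integrable function on $\R^2$ by
\[F(s,t)=\iint\big(\psi(x+se+ite)-\kappa\cdot(x+se)\big)\chi(x)\alpha(e)\,dx\,de-\frac{c_0}2|t|.\]
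By \eqref{oscillation}, $(\partial_s^2+\partial_t^2)F\ge0$, so $F$ agrees almost everywhere with a subharmonic function. By \eqref{slow}, $F\le-c_0|t|/4$. A subharmonic function on the plane that is bounded above is constant, and no finite constant satisfies this bound. This contradiction shows that $\varphi|_U$ is a constant $\varphi_0$. It is finite, because $U$ is not pluripolar.

\emph{Step 4. Conclusion.} Let $B\subset U$ be a closed ball. By (P2), $\limsup_n\max_B\varphi_n\le\varphi_0$. Suppose that $\max_B\varphi_n\le\varphi_0-\epsilon$ along a subsequence, for some $\epsilon>0$. Then (P3) gives $\varphi_n\le\varphi_0-\epsilon+C|y|$ in a fixed complex neighbourhood of the centre of $B$. The same bound holds for $\varphi$, which is impossible. Hence
\[R_n^{-1}\log\max_B|f_n|\longrightarrow\varphi_0\]
for every closed ball $B\subset U$, and the proposition follows.
\end{proof}

\end{document}
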